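\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assA}{Assumption ``Regular traps''}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\ind}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Return probabilities among i.i.d.\ conductances]{Anomalous return probabilities among i.i.d.\ conductances:
\textit{wells and walls in high dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

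\begin{abstract}
We consider the random walk among positive i.i.d.\ conductances on $\Z^d$, $d\ge5$, whose quenched return probability may decay more slowly than $n^{-d/2}$. For integrable conductances with polynomial tails at $0$ and at $+\infty$, we compute the almost sure decay exponent. For bounded conductances with $\P(c<\varepsilon)\asymp\varepsilon^\gamma$, the transition to Gaussian decay occurs at $\gamma_c=\frac{d(d-4)}{8(d-2)(2d-1)}$. For an arbitrary law, we give a necessary and sufficient moment condition for the local limit theorem at the origin. In the anomalous phase, under regular variation, the rescaled return probability converges in distribution to a stable law of index $d/(2d-4)$. The anomaly is due to edges of large conductance (\emph{wells}), to edges enclosed by small conductances (\emph{walls}), and to combinations of the two.
\end{abstract}

\maketitle

\section{Introduction}

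The random walk among positive, integrable, i.i.d.\ conductances on $\Z^d$, $d\geq 2$, always satisfies a quenched invariance principle \cite{ABDH}. Its return probability is more sensitive to the disorder, as Fontes and Mathieu \cite{FM} first observed for the annealed law of a related model. For bounded i.i.d.\ conductances and $d\ge5$, Berger, Biskup, Hoffman and Kozma \cite{BBHK} proved that the quenched return probability is $o(n^{-2})$, and that no better bound holds for all laws. Dimension four, where the anomaly is only logarithmic, and the trapping mechanism are studied in \cite{BB,BLRV}. We refer to \cite{And,Bi} for surveys.

The basic test case is that of bounded conductances with $\P(c<\varepsilon)\asymp\varepsilon^\gamma$. Boukhadra \cite{Bo1,Bo2,Bo3} showed that the decay is anomalous for small $\gamma$, with lower bounds whose exponent approaches $2$ as $\gamma\to0$, and that the exponent is $d/2$ for large $\gamma$. Boukhadra, Kumagai and Mathieu \cite{BKM} obtained near-diagonal Gaussian bounds and a local limit theorem for the constant speed walk when $\gamma>d/(8d-4)$. Below that value, traps of depth $n$ appear in the box of side $\sqrt n$. To our knowledge, two questions have remained open: at which $\gamma$ does the return probability become anomalous, and how does it decay in that case?

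We answer both questions, and allow a heavy tail at $+\infty$ as well. The main idea comes from the work of Berger and Salvi \cite{BS} on the biased walk in dimension one. There the depth of a trap is the ratio of a large conductance (a well) to an independent small one (a wall). The tail of this ratio fixes the scale, shallow traps can be discarded, and the deep ones form a Poisson process. We show that the same scheme describes the heat kernel of the unbiased walk in high dimension.

\subsection{General setting}
Throughout, $d\ge5$. Under $\P$, the conductances $\omega=(c_e)$ of the edges of $\Z^d$ are i.i.d.\ copies of a variable $c\in(0,\infty)$. Let $\mu(x)=\sum_{e\ni x}c_e$ and $\bar\mu=2d\,\E[c]$. Under $P^\omega_x$, the walk $(X_n)$ starts at $x$ and crosses an edge $e\ni y$ from $y$ with probability $c_e/\mu(y)$. We set
\[
p_n(x,y)=\frac{P_x^\omega(X_n=y)}{\mu(y)},\qquad g(x,y)=\sum_{n\ge0}p_n(x,y),\qquad r_n=p_{2n}(0,0).
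\]
If $\E[c]<\infty$, then by \cite{ABDH}, for a.e.\ $\omega$, $X_n/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2\mathrm{Id})$ and $g(0,x)\sim\mathfrak g\,|x|_2^{2-d}$. Here $\sigma,\mathfrak g>0$ are deterministic.

An edge $e$ touches $4d-2$ other edges, which form a set $\partial e$. Let $m$ be the maximum of $4d-2$ independent copies of $c$, taken independent of $c$, and put
\[
s=\frac{d}{2d-4}\in(0,1).
\]

\subsection{Main results}
We start with the decay exponent.

\begin{theorem}\label{thm:exp}
Suppose that, for some $\alpha_0\in(0,\infty]$ and $\alpha_\infty\in(1,\infty]$,
\[
\lim_{\varepsilon\to0}\frac{\log\P(c<\varepsilon)}{\log\varepsilon}=\alpha_0,\qquad
\lim_{t\to\infty}\frac{\log\P(c>t)}{\log t}=-\alpha_\infty .
\]
Then $\P$-a.s.\ $r_n=n^{-\theta_*+o(1)}$, where
\[
\theta_*=\min\Big\{\frac d2,\ \ 1+\frac{2d-4}{d}\,\alpha_\infty,\ \ 2+\frac{2d-4}{d}\,(4d-2)\,\alpha_0\Big\}.
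\]
\end{theorem}

The next result requires no regularity of the tails.

\begin{theorem}\label{thm:crit}
Let $\theta\in(2,d/2]$, and consider the condition
\begin{equation}\label{M}
\E\big[c^{\,s(\theta-1)}\big]<\infty\quad\text{and}\quad\E\big[m^{-s(\theta-2)}\big]<\infty .
\end{equation}
\begin{itemize}
\item[(i)] If \eqref{M} holds and $\E[c]<\infty$, then $\P$-a.s.\ $r_n=2\bar\mu^{-1}(4\pi\sigma^2n)^{-d/2}+o(n^{-\theta})$.
\item[(ii)] If \eqref{M} fails, then $\P$-a.s.\ $\limsup_n n^\theta r_n=\infty$.
\end{itemize}
In particular, the quenched local limit theorem holds at the origin if and only if
\[
\E\big[c^{\,d/4}\big]<\infty\quad\text{and}\quad\E\Big[m^{-\frac{d(d-4)}{4(d-2)}}\Big]<\infty .
\]
\end{theorem}

For bounded conductances with $\P(c<\varepsilon)\asymp\varepsilon^\gamma$, the last condition reads
\[
\gamma>\gamma_c:=\frac{d(d-4)}{8(d-2)(2d-1)} .
\]
This is less than half of the value in \cite{BKM}. For $d=5$ it is $5/216$, against $5/36$.

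To go beyond the exponent, we use the tail of the ratio between a well and its wall:
\[
\rho=\frac{c}{m\wedge1},\qquad \Psi(t)=\E\big[c^s;\ \rho>t\big].
\]

\begin{assA}
We have $\E[c]<\infty$, and $\Psi$ is regularly varying with index $-\alpha<0$, where $2+\alpha/s<d/2$.
\end{assA}

Suppose that the two tails of $c$ are regularly varying, with $\alpha_\infty>1$ and $\alpha_0>0$, or that one is and the other vanishes. After tilting by $c^s$, the ratio $\rho$ is still a product of two independent variables. Hence $\Psi$ is regularly varying with $\alpha=\min\{\alpha_\infty-s,(4d-2)\alpha_0\}$, see \cite{EG,Cl}, and the assumption just says that $\theta_*<d/2$.

Let $\kappa_e$ be the effective conductance from the pair of endpoints of $e$ to infinity. It does not depend on $c_e$. Define
\[
\xi_e=\xi_e(n)=\frac{\kappa_e^2}{c_e}\,\e^{-n\kappa_e/c_e},\qquad B_n=\E[\xi_e(n)^s]^{1/s}.
\]

\begin{theorem}\label{thm:stable}
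Under Assumption ``Regular traps'', $B_n\asymp n^{-2}\Psi(n)^{1/s}$, and under $\P$
\[
\frac{r_n}{B_n}\ \Longrightarrow\ \mathfrak g^2\big(d\,V_d\,\Gamma(1-s)\big)^{1/s}\,Z .
\]
Here $V_d$ is the volume of the Euclidean unit ball, and $Z$ is the stable variable with $\mathbf E[\e^{-\lambda Z}]=\e^{-\lambda^s}$.
\end{theorem}

\subsection{The three kinds of traps}
Here is the heuristic picture. An edge $e$ at position $x$ is reached with probability about $\kappa_e g(0,x)$. It holds the walk for a time of order $c_e/\kappa_e$, after which the walk has to find the origin again. This adds $g(0,x)^2\xi_e$ to $r_n$. Since $g(0,x)^2\asymp|x|^{-d/s}$ is summable, the traps of depth about $n$ that are closest to the origin dominate, and $s$ is the index of the limit.

Take $\P(c>t)\sim C t^{-\alpha_\infty}$ and $\P(c<\varepsilon)\sim C'\varepsilon^{\alpha_0}$, with $\theta_*<d/2$. We find the trichotomy of \cite{BS}.
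\begin{itemize}
\item[(i)] If $\alpha_\infty-s<(4d-2)\alpha_0$, the relevant traps are \emph{wells}: $c_e\asymp n$ and $\kappa_e\asymp1$.
\item[(ii)] If $\alpha_\infty-s>(4d-2)\alpha_0$, they are made by \emph{walls}: $c_e\asymp1$ and $\kappa_e\asymp1/n$. These are the traps of \cite{BBHK}.
\item[(iii)] In case of equality, they are \emph{well-and-walls}: $c_e\gg1\gg\kappa_e$.
\end{itemize}
In the first two cases $B_n\asymp n^{-\theta_*}$. In the third $\Psi(t)\asymp t^{-\alpha}\log t$, so $B_n\asymp n^{-\theta_*}(\log n)^{2-4/d}$.

\subsection{Organization of the paper and outline of the proofs}
Section~\ref{sec:prel} recalls the results of \cite{ABDH} and compares $r_n$ with an $\ell^2$ norm. Section~\ref{sec:traps} defines the depth of a site and lists its properties, which are proved in Appendix~\ref{app}. The argument then has three parts.

\begin{description}
\item[Part 1] Section~\ref{sec:red}. A Poincar\'e inequality shows that the sites of depth at most $\delta n$ carry only the Gaussian part of the $\ell^2$ norm, up to a small error. Deeper sites are controlled by the Green function. This gives the upper bounds.
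\item[Part 2] Section~\ref{sec:low}. Sending the walk through a single trap gives the lower bounds.
\item[Part 3] Section~\ref{sec:stable}. We compute the heat kernel inside the deep traps and sum their contributions by Poisson approximation.
\end{description}

Cutting out the regions of atypical conductances is a device from \cite{Ma,BP}. Part~1 is a variant of Nash's method, in the spirit of \cite{MO}, and uses a multiscale Poincar\'e inequality as in \cite{AKM}. For the variable speed walk, the effect of extreme traps on the bottom of the spectrum is studied in \cite{Fl}.

\section{Preliminaries: Green function and $\ell^2$ norms}\label{sec:prel}

We write $|x|$ for the sup norm and $\br x=1+|x|$. An edge is viewed as the set of its two endpoints, and is located at its midpoint. Constants $C$ depend only on $d$ and the law of $c$, unless a subscript says otherwise. In particular $C_\omega$ is a.s.\ finite. The probability of hitting $y$ from $x$ is $H(x,y)=g(x,y)/g(y,y)$, and $g(x,x)$ is the effective resistance from $x$ to infinity.

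Besides the central limit theorem, we use the following result, which needs no moment assumption.

\begin{theorem}[{\cite[Thm.~1.2]{ABDH}}]\label{thm:ABDH}
There is a stationary field $(R_x)$ with stretched exponential tails such that $g(x,y)\le C|x-y|^{2-d}$ whenever $|x-y|\ge R_x$. Moreover $\P$-a.s.\ $g(0,x)\sim\mathfrak g|x|_2^{2-d}$ as $|x|\to\infty$.
\end{theorem}

In particular $C_\omega^{-1}\br x^{-d/s}\le g(0,x)^2\le C_\omega\br x^{-d/s}$ for all $x$. For a non-negative field $Y$, indexed by sites or by edges, we therefore set $\cS[Y]=\sum_x\br x^{-d/s}Y_x$.

\begin{lemma}\label{lem:sum}
If the $Y_x$ are identically distributed, then $\P(\cS[Y]>u)\le Cu^{-s}\E[Y_x^s]$ for all $u>0$.
\end{lemma}

\begin{proof}
The probability is at most $\sum_x\E[1\wedge(\br x^{-d/s}Y_x/u)]$. Since $s<1$, we have $\sum_x1\wedge(\br x^{-d/s}y)\le Cy^s$ for all $y\ge0$.
\end{proof}

Let $\|f\|^2=\sum_x\mu(x)f(x)^2$ and $\cE(f)=\sum_ec_e(\nabla f(e))^2$. For $1\le k\le n/2$ define
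\[
v_{n,k}(x)=\frac1{2k}\sum_{j=n}^{n+2k-1}p_j(0,x).
\]
Then $\mu v_{n,k}$ is a probability measure on $[-2n,2n]^d$.

\begin{lemma}\label{lem:v}
We have $r_{n+2k}\le2\|v_{n,k}\|^2\le r_n$ and $\cE(v_{n,k})\le r_{\lfloor n/2\rfloor}/(2n)$.
\end{lemma}

\begin{proof}
By the spectral theorem, $(r_n)$ is non-increasing and convex. Now $\|v_{n,k}\|^2$ is the average of the numbers $p_{j+j'}(0,0)$, and the sum $j+j'$ is odd for half of the pairs. This gives the first claim. For the second, $v_{n,k}$ is an average of functions $v_{j,1}$ with $j\ge n$, and
\[
4\,\cE(v_{j,1})=r_j-r_{j+1}\le r_n-r_{n+1}\le2r_{\lfloor n/2\rfloor}/n.\qedhere
\]
\end{proof}

\section{Definition of traps and their properties}\label{sec:traps}

\subsection{Islands and depth}
Fix $A\ge1$ such that $p_0=\P(c\notin[A^{-1},A])$ is small enough, depending on $d$. A site is \emph{bad} if it belongs to an edge with conductance outside $[A^{-1},A]$. Two sites are $*$-adjacent if $|x-y|=1$. The \emph{filling} of a finite set is the complement of the infinite nearest-neighbour component of its complement.

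\begin{definition}
An \emph{island} is a maximal filling of a $*$-connected component of bad sites. Its boundary $\partial I$ is the set of sites outside $I$ that are $*$-adjacent to $I$.

For $x$ in an island $I$, let $\ell(x)=|I|$, and let $b(x)$ be the largest $b$ such that $x$ is joined to $\partial I$ by a path of conductances at least $b$. Outside the islands, let $\ell(x)=1$ and $b(x)=A^{-1}$. The \emph{depth} of $x$ is
\[
\Delta(x)=L(x)\,\frac{\mu(x)}{b(x)},\qquad\text{where }\ L(x)=\sup_z\frac{\ell(z)^2}{\br{z-x}} .
\]
\end{definition}

Note that $b(x)\le A$, that $\ell(x)^2\le L(x)$, and that $L(y)\le\br{y-x}L(x)$. Let $\cQ_j$ be the partition of $\Z^d$ into dyadic cubes of side $2^j$, and let $\Lambda(Q)=\sum_{x\in Q}\ell(x)^2$.

\subsection{Properties of traps}
We need four facts, all proved in Appendix~\ref{app}:
\begin{itemize}
\item[1.] islands are small (Lemma~\ref{lem:isl});
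\item[2.] a function can be made constant on each island at little cost (Lemma~\ref{lem:flat});
\item[3.] the depth measures the number of returns to a site (Lemma~\ref{lem:depth});
\item[4.] a deep site comes from a well and an independent wall (Lemma~\ref{lem:ww}).
\end{itemize}

\begin{lemma}\label{lem:isl}
Almost surely, the islands are finite, disjoint and not $*$-adjacent, they cover the bad sites, and each $\partial I$ is connected. All moments of $L(0)$ are finite. Almost surely, for $n$ large, $L\le n^{1/8}$ on $[-3n,3n]^d$, and every dyadic cube $Q\subset[-3n,3n]^d$ of side at least $n^{1/(8d)}$ satisfies $\Lambda(Q)\le C|Q|$ and has at least half of its sites outside the islands.
\end{lemma}

Choose a site $x_I\in\partial I$ for each island. Given a finitely supported $f$, let $f_0$ be equal to $f(x_I)$ on each island $I$, and to $f$ elsewhere. Let $f_j(x)$ be the average of $f_0$ over the cube of $\cQ_j$ containing $x$.

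\begin{lemma}\label{lem:flat}
There are numbers $\cE_I(f),\cE_Q(f)\ge0$, with $\sum_I\cE_I(f)\le C\cE(f)$ and $\sum_{Q\in\cQ_j}\cE_Q(f)\le C\cE(f)$ for each $j\ge1$, such that
\begin{align}
(f(x)-f_0(x))^2&\le C\,|I|\,b(x)^{-1}\,\cE_I(f)&&\text{for }x\in I,\label{flat1}\\
(f_{j-1}(x)-f_j(x))^2&\le C\,4^{j(1-d)}\Lambda(Q)\,\cE_Q(f)&&\text{for }x\in Q\in\cQ_j.\label{flat2}
\end{align}
\end{lemma}

\begin{lemma}\label{lem:depth}
For all $x$, we have $C^{-1}\Delta(x)L(x)^{-2}\le\mu(x)g(x,x)\le C\Delta(x)$.
\end{lemma}

A \emph{barrier} around an edge $e$ is the set of edges joining a finite connected set $S\supset e$ to the infinite component of $S^c$. The \emph{wall} of $e$ is
\[
w_e=A^{-1}\wedge\inf_{\Pi}\max_{f\in\Pi}c_f ,
\]
where $\Pi$ runs over the barriers around $e$. Let $L_e$ be the value of $\max_{x\in e}L(x)$ when $c_e$ is replaced by $2A$, and put $D_e=L_e(1+c_e/w_e)$. Finally, $e(x)$ denotes an edge of largest conductance at $x$, chosen by a translation invariant rule.

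For Theorem~\ref{thm:stable} we also need to control the surroundings of $e$. Assumption ``Regular traps'' implies that $\P(m<\varepsilon)$ decays polynomially, so that $\E[c^{-\beta}]<\infty$ for some $\beta>0$. Under that assumption we set
\[
M_e=1+\sum_{f\neq e}\br{f-e}^{-d-1}\big(c_f+c_f^{-\beta}\ind_{\{f\notin\partial e\}}\big),
\]
and otherwise we set $M_e=1$. The triple $(w_e,L_e,M_e)$ is independent of $c_e$.

\begin{lemma}\label{lem:ww}
If $e=e(x)$, then $\mu(x)\le2d\,c_e$, $L(x)\le L_e$ and $\Delta(x)\le CD_e$. For every edge, $c_e/\kappa_e\le CD_e$. For all $p\ge0$ and $t\geq 0$,
\begin{equation}\label{ww}
\E\big[c_e^sL_e^pM_e;\ c_e/w_e>t\big]\le C_p\,\Psi(t/A).
\end{equation}
\end{lemma}

\section{Reduction to deep traps}\label{sec:red}

In this section $\E[c]<\infty$. Given $\delta\in(0,1)$ and $n$, let
\[
V(x)=\mu(x)\ind_{\{\Delta(x)\le\delta n\}},\qquad V(Q)=\sum_{x\in Q}V(x).
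\]
Let $J$ be the largest integer with $4^J\le\delta n$, and let $\cQ$ be the set of cubes of $\cQ_J$ that meet $[-2n,2n]^d$.

\begin{proposition}\label{prop:shallow}
There is a constant $C_0$ such that, for each $\delta\in(0,1)$, a.s.\ for $n$ large, the following holds. All $Q\in\cQ$ satisfy $V(Q)\ge|Q|/C_0$, and all $f\ge0$ supported in $[-2n,2n]^d$ satisfy
\begin{equation}\label{shallow}
\sum_xV(x)f(x)^2\le\sum_{Q\in\cQ}\frac{1}{V(Q)}\Big(\sum_{x\in Q}\mu(x)f(x)\Big)^2+C_0\,\delta n\,\cE(f).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:isl}, half of the sites of $Q$ lie outside the islands. These have $\mu\ge A^{-1}$ and $\Delta\le Cn^{1/8}$, which gives the first claim.

On each cube, we split the sum of $Vf^2$ into its mean and variance parts. Since $f_J$ is constant on the cube, it suffices to prove that $\|f-f_J\|_V^2\le C\delta n\,\cE(f)$, where $\|\cdot\|_V$ is the $\ell^2(V)$ norm on $\bigcup\cQ$. On an island we have $V(x)/b(x)\le\delta n/|I|^2$, so \eqref{flat1} gives $\|f-f_0\|_V^2\le C\delta n\,\cE(f)$. By \eqref{flat2},
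\[
\|f_{j-1}-f_j\|_V^2\le CK_j\,\cE(f),\qquad K_j:=\max_Q4^{j(1-d)}V(Q)\Lambda(Q),
\]
where $Q$ runs over the cubes of $\cQ_j$ inside $[-3n,3n]^d$. It remains to show that
\begin{equation}\label{Kj}
\sum_{j=1}^JK_j^{1/2}\le C\sqrt{\delta n}.
\end{equation}
We will use that the $\mu(x)$ are independent for $x$ of a given parity.

\smallskip\noindent\emph{Small scales: $2^j\le n^{1/(8d)}$.} Call $x$ heavy if $\mu(x)>\sqrt n$. A given cube contains $k$ heavy sites of the same parity with probability at most $(Cn^{-3/8})^k$. Taking $k=3(d+2)$, the Borel--Cantelli lemma shows that eventually each cube contains at most $2k$ heavy sites.

For any $x\in Q$ we have $\Lambda(Q)\le2^{j(d+1)}L(x)$ and $V(x)L(x)\le A\delta n$. The heavy sites thus contribute at most $C2^{j(3-d)}\delta n$ to $K_j$. The other sites contribute at most $4^jn^{1/2}n^{1/8}$. Hence $K_j\le C4^{-j}\delta n+n^{3/4}$.

\smallskip\noindent\emph{Large scales: $2^j>n^{1/(8d)}$.} We have $V\le\mu\wedge An$. If $S$ is the sum of $\mu\wedge An$ over one parity class of $Q$, then $\E[\e^{S/(An)}]\le\e^{2\bar\mu|Q|/(An)}$. By Markov's inequality and Borel--Cantelli, eventually $V(Q)\le C(|Q|+n\log n)$ for all cubes. Since $\Lambda(Q)\le C|Q|$, we get $K_j\le C4^j+Cn^{1-1/(8d)}$.

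Summing over the $O(\log n)$ scales gives \eqref{Kj} for $n$ large.
\end{proof}

For the deep sites, Lemma~\ref{lem:depth} gives, for every $j$,
\[
p_j(0,x)\le\frac{H(0,x)}{\mu(x)}=\frac{g(0,x)}{\mu(x)g(x,x)}\le C\,g(0,x)\,\frac{L(x)^2}{\Delta(x)}.
\]
Therefore
\begin{equation}\label{deep}
\mu(x)v_{n,k}(x)^2\ind_{\{\Delta(x)>t\}}\le C_\omega\br x^{-d/s}W_x(t),\qquad
W_x(t):=\frac{\mu(x)L(x)^4}{\Delta(x)^2}\ind_{\{\Delta(x)>t\}}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:crit}(i)]
Let $\nu_n=\mu v_{n,1}$, let $\varphi_n$ be the density of $\mathcal N(0,n\sigma^2\mathrm{Id})$, and put $G=\bar\mu^{-1}(4\pi\sigma^2)^{-d/2}$. Then $\bar\mu^{-1}\int\varphi_n^2=Gn^{-d/2}$. We claim that
\begin{equation}\label{gauss}
\limsup_{n\to\infty}n^{d/2}\sum_{Q\in\cQ}\frac{\nu_n(Q)^2}{V(Q)}\le G .
\end{equation}
The number of cubes within distance $K\sqrt n$ of the origin is bounded. For these cubes, the ergodic theorem applied to $\mu$ and to $\mu\ind_{\{\Delta\le T\}}$, with $T$ large, gives $V(Q)\sim\mu(Q)\sim\bar\mu|Q|$. The central limit theorem gives $\nu_n(Q)=\int_Q\varphi_n+o(1)$. By Cauchy--Schwarz, they contribute at most $G$ to \eqref{gauss}. The other cubes contribute at most $C_\delta\limsup_n\nu_n(|x|>K\sqrt n)$, which vanishes as $K\to\infty$. This proves \eqref{gauss}.

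We also have $\|v_{n,1}\|^2\ge\sum_Q\nu_n(Q)^2/\mu(Q)$. Letting $n\to\infty$, then $K\to\infty$ and $\delta\to0$, the same asymptotics give the familiar lower bound
\begin{equation}\label{cltlow}
\liminf_{n\to\infty}n^{d/2}r_n\ge2G .
\end{equation}

Now Lemma~\ref{lem:v}, together with \eqref{shallow}, \eqref{deep} and \eqref{gauss}, shows that for $n$ large
\begin{equation}\label{rec}
r_{n+2}\le(2G+o(1))\,n^{-d/2}+C_0\,\delta\,r_{\lfloor n/2\rfloor}+C_\omega\,\cS[W(\delta n)].
\end{equation}
So far we have only used $\E[c]<\infty$.

By independence, \eqref{M} gives $\E[c^s\rho^{s(\theta-2)}]<\infty$. By Lemma~\ref{lem:ww}, the field $Y=\mu L^4\Delta^{\theta-2}$ then satisfies $\E[Y_0^s]<\infty$, so that $\cS[Y]<\infty$ a.s.\ by Lemma~\ref{lem:sum}. By dominated convergence,
\[
t^\theta\,\cS[W(t)]\le\cS\big[Y\ind_{\{\Delta>t\}}\big]\to0\qquad\text{as }t\to\infty.
\]
If $C_0\delta2^\theta<1$, it follows from \eqref{rec} that $n^\theta r_n$ is bounded, and then that
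\[
\limsup_{n\to\infty}n^\theta r_n\le\frac{2G\,\ind_{\{\theta=d/2\}}}{1-C_0\delta2^\theta}.
\]
We conclude by letting $\delta\to0$ and using \eqref{cltlow}.
\end{proof}

\section{Contribution of a single trap}\label{sec:low}

For $x\in4\Z^d$, let $e_x=\{x,x+(1,0,\dots,0)\}$, $c_x=c_{e_x}$ and $m_x=\max_{f\in\partial e_x}c_f$. Let $\mathbb G$ be the network obtained by deleting the endpoints of all the $e_x$. The pairs $(c_x,m_x)$ are i.i.d.\ copies of $(c,m)$, and they are independent of $\mathbb G$.

The network $\mathbb G$ is connected. It contains the axis-parallel lines through $4\Z^d+(2,\dots,2)$, which form a copy of $\Z^d$ with i.i.d.\ conductances, so it is transient. Let $\cA$ be the set of $x\in4\Z^d$ such that every site adjacent to $e_x$ has resistance to infinity at most $K$ in $\mathbb G$. We fix $K$ so large that $\cA$ has positive density.

\begin{lemma}\label{lem:one}
If $x\in\cA$, $m_x\le A$ and $1\le n\le c_x/m_x$, then $\sum_{k\ge n}r_k\ge C_\omega^{-1}m_x\br x^{-d/s}$.
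\end{lemma}

\begin{proof}
We have $g(x,x)\le1/c_x+1/m_x+K\le C/m_x$. Started at $x$, the walk makes its first $2n$ steps along $e_x$ with probability at least $(1+2dm_x/c_x)^{-2n}\ge\e^{-4d}$. By the Markov property,
\[
\sum_{j\ge2n}p_j(0,0)\ge H(0,x)\,\e^{-4d}\,g(x,0)\ge C^{-1}m_x\,g(0,x)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}(ii)]
Let $Y_x=c_x^{\theta-1}m_x^{2-\theta}\ind_{\{m_x\le c_x\wedge A\}}$. Taking $n=\lfloor c_x/m_x\rfloor$ in Lemma~\ref{lem:one}, we get
\[
\sup_{n\geq 1}n^{\theta-1}\sum_{k\ge n}r_k\ge C_\omega^{-1}\sup_{x\in\cA}\br x^{-d/s}Y_x .
\]
If \eqref{M} fails, then $\E[Y_0^s]=\infty$, so $\sum_{x\in\cA}\P(Y_0^s>T\br x^d)=\infty$ for every $T$. By the second Borel--Cantelli lemma, applied conditionally on $\mathbb G$, the right-hand side above is a.s.\ infinite. This rules out $r_n=O(n^{-\theta})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
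We have $\theta_*>2$, and \eqref{M} holds for $2<\theta<\theta_*$. Hence $r_n\le n^{-\theta_*+o(1)}$. If $\theta_*=d/2$, we conclude by \eqref{cltlow}. Otherwise fix $\varepsilon>0$.

\textbullet\ Suppose that $\theta_*=1+\alpha_\infty/s$. The event $\{c_x\ge An,\ A^{-1}\le m_x\le A\}$ has probability $n^{-\alpha_\infty+o(1)}$. A.s.\ for $n$ large, it occurs for some $x\in\cA$ with $\br x^d\le n^{\alpha_\infty+\varepsilon}$.

\textbullet\ Suppose that $\theta_*=2+\alpha'/s$, with $\alpha'=(4d-2)\alpha_0$. The event $\{c_x\ge A^{-1},\ n^{-1-\varepsilon}\le m_x\le(An)^{-1}\}$ has probability $n^{-\alpha'+o(1)}$. A.s.\ for $n$ large, it occurs for some $x\in\cA$ with $\br x^d\le n^{\alpha'+\varepsilon}$.

In both cases Lemma~\ref{lem:one} gives $\sum_{k\ge n}r_k\ge n^{1-\theta_*-o(1)}$, since $\varepsilon$ is arbitrary. By the upper bound, the terms with $k>n^{1+\varepsilon}$ are negligible in this sum. The others add up to at most $n^{1+\varepsilon}r_n$, and the result follows.
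\end{proof}

\section{Convergence to the stable law}\label{sec:stable}

We now prove Theorem~\ref{thm:stable}. By Potter's bound, $\Psi(t/y)\le Cy^{\alpha+s}\Psi(t)$ for all $t>0$ and $y\ge1$. We split according to the dyadic size of $L_e$, and apply \eqref{ww} with a larger $p$. This gives, for all $t>0$,
\begin{equation}\label{tail}
\E\big[c_e^sL_e^pM_e;\ D_e>t\big]\le C_p\Psi(t),\qquad\text{and hence}\qquad\E[W_0(t)^s]\le Ct^{-2s}\Psi(t).
\end{equation}

Next, $\E[c_e^s;\,c_e/\kappa_e>t]\asymp\Psi(t)$. The upper bound follows from \eqref{tail}. For the lower bound, use $\kappa_e\le4d\max_{\partial e}c_f$ and $\E[c^s;\rho>t,m\le A]\ge\P(m\le A)\Psi(t)$.

Write $u_e=n\kappa_e/c_e$, so that $\xi_e=n^{-2}c_eu_e^2\e^{-u_e}$. By the above, $\E[c_e^s;u_e<y]\le C(1+y)^{\alpha+s}\Psi(n)$ for all $y>0$. Since $\alpha>0$, we also have $\E[c_e^s;C^{-1}\le u_e<1]\ge C^{-1}\Psi(n)$ for $C$ and $n$ large. It follows that
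\begin{equation}\label{Bn}
B_n^s\asymp n^{-2s}\Psi(n),\qquad
\lim_{\delta\to0}\limsup_{n\to\infty}B_n^{-s}\,\E\big[\xi_e^s;\ u_e\notin[\delta,\delta^{-1}]\big]=0 .
\end{equation}
The same bounds give $n\,|\frac{d}{dn}B_n^s|\le CB_n^s$, so that $B_{n'}\sim B_n$ whenever $n'\sim n$.

Fix $\eta>0$, small enough in terms of $d$ and the law of $c$. In particular we require that $n^{-d/2+5\eta}=o(B_n)$. Constants $C$ in exponents will not depend on $\eta$.

\begin{definition}
An edge $e=\{x,x'\}$ is \emph{clean} if $L_e,M_e,R_x,R_{x'}\le n^\eta$. We let $\cT$ be the set of clean edges with $|e|\le n^{1/4}$ and $\delta\le u_e\le\delta^{-1}$.
\end{definition}

By \eqref{tail}, and by H\"older's inequality for the condition on $R$, we have for fixed $p$ and $\varepsilon>0$
\begin{equation}\label{unclean}
\E\big[c_e^sL_e^p;\ D_e>\varepsilon n,\ e\text{ not clean}\big]=o(\Psi(n)).
\end{equation}
We call a random variable $Y_{n,\delta}$ \emph{negligible} if $\lim_{\delta\to0}\limsup_n\P(|Y_{n,\delta}|>uB_n)=0$ for all $u>0$. Let $k_n=\lfloor n/\log n\rfloor$ and $v_n=v_{n,k_n}$. The proof has four steps.

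\subsection{Step 1: tightness}
Take $\delta_0<1$ with $C_0\delta_0\le2^{-d}$. Iterating \eqref{rec}, we get
\[
r_n\le C_\omega n^{-d/2}+C_\omega\,\cS\Big[\sum_{j\ge0}2^{-jd}\,W(\delta_0n2^{-j-1})\Big].
\]
By \eqref{tail} and the subadditivity of $y\mapsto y^s$, the field in brackets has $s$-th moment at most
\[
CB_n^s\sum_{j\geq 0}2^{-j(ds-3s-\alpha)}\le CB_n^s .
\]
Lemma~\ref{lem:sum} shows that $(r_n/B_n)$ is tight.

\subsection{Step 2: reduction to the edges of $\cT$}
We claim that
\begin{equation}\label{negl}
\sum_{x\notin\bigcup\cT}\mu(x)v_n(x)^2\qquad\text{and}\qquad\sum_{e\notin\cT}\br e^{-d/s}\xi_e\qquad\text{are negligible.}
\end{equation}
By Proposition~\ref{prop:shallow}, the sites with $\Delta(x)\le\sqrt\delta\,n$ contribute at most $C_\delta n^{-d/2}+C_0\sqrt\delta\,r_{\lfloor n/2\rfloor}$ to the first sum. This is negligible by Step~1. For the other sites we use \eqref{deep} with $W_x=W_x(\sqrt\delta\,n)$. Since $e=e(x)$ is not in $\cT$, one of four cases occurs.

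\textbullet\ $u_e>1/\delta$. We have
\begin{equation}\label{gk}
1/\kappa_e\le g(x,x)\le1/\kappa_e+1/c_e\qquad\text{for }x\in e .
\end{equation}
So $\mu(x)g(x,x)\le C\delta n$, and Lemma~\ref{lem:depth} forces $L(x)^2\ge\delta^{-1/2}/C$. By \eqref{tail} with $p$ large, this event contributes at most $C\delta B_n^s$ to $\E[W_x^s]$.

\textbullet\ $u_e<\delta$. By \eqref{gk} and Lemma~\ref{lem:depth}, $\Delta(x)>n/(C\delta)$. The contribution to $\E[W_x^s]$ is at most $C\delta^{2s}B_n^s$.

\textbullet\ $e$ is not clean. The contribution to $\E[W_x^s]$ is $o(B_n^s)$, by \eqref{unclean}.

These three cases are therefore negligible, by Lemma~\ref{lem:sum}.

\textbullet\ $e$ is clean, $u_e\ge\delta$ and $|e|>n^{1/4}$. Then $\kappa_e\le CM_e\le Cn^\eta$, so $c_e\le C_\delta n^{1+\eta}$ and $W_x\le C_\delta n^{5\eta-1}$. The sum of $\br x^{-d/s}W_x$ over such sites has expectation at most
\[
C_\delta\,n^{(d-d/s)/4}\,n^{(5\eta-1)(1-s)}B_n^s=C_\delta\big(n^{-d/2+5\eta}\big)^{1-s}B_n^s=o(B_n).
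\]

The second sum in \eqref{negl} splits into the same cases. The first two are covered by \eqref{Bn}, and the last two are handled as above, since $\xi_e\le c_e/n^2$.

\subsection{Step 3: the heat kernel in a trap}
Let $e=\{x,x'\}$ be clean and $y\notin e$. Some axis-parallel half-line from $y$ avoids both endpoints of $e$. If $y$ is in an island, this half-line leaves the island within $L(y)\le n^\eta\br{y-x}$ steps. Its edges satisfy $c_f^{-\beta}\le n^\eta\br{f-e}^{d+1}$, which bounds $b(y)$ from below. Lemma~\ref{lem:depth} gives the first of the bounds
\begin{equation}\label{clean}
g(y,y)\le\big(n^\eta\br{y-x}\big)^C,\qquad g(x,y)\le n^{C\eta}\br{y-x}^{2-d}.
\end{equation}
The second follows from $g(x,y)\le g(y,y)$ when $|y-x|<n^\eta$, and from Theorem~\ref{thm:ABDH} otherwise.

\begin{proposition}\label{prop:trap}
For fixed $\delta$, a.s., uniformly over $e=\{x,x'\}\in\cT$, we have $\mu(x)\sim c_e$ and
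\[
\mu(x)v_n(x)^2\sim\tfrac14\,g(0,x)^2\,\xi_e .
\]
\end{proposition}

\begin{proof}
Let $f\in\partial e$, and let $z$ be its endpoint outside $e$. The triangle inequality for resistances gives $1/\kappa_e\le1/c_f+g(z,z)$. Since $c_f\le Cn^\eta$, \eqref{clean} yields $c_f\le n^{C\eta}\kappa_e\le C_\delta n^{C\eta-1}c_e$. Hence $\mu(x)$ and $\mu(x')$ are both $c_e(1+O(n^{-1/2}))$. By \eqref{gk}, the probability of never returning to $x$ is
\[
q=\frac1{\mu(x)g(x,x)}=\frac{u_e}{n}\big(1+O(n^{-1/2})\big).
\]

Let $\Theta$ be a random integer with law $p_j(0,x)/g(0,x)$, $j\ge0$. Decomposing paths at their visits to $x$, we can write $\Theta=T+\tau_1+\dots+\tau_N$ with independent variables. Here $T$ is the hitting time of $x$ from $0$, and each $\tau_i\ge2$ is a return time to $x$, all conditioned to be finite. The variable $N$ equals $j$ with probability $q(1-q)^j$.

By reversibility, an excursion from $x$ visits $y\neq x$ on average $\mu(y)H(y,x)/\mu(x)$ times. Using $H(y,x)\le\kappa_eg(x,y)$, \eqref{clean} and $2d-4\ge d+1$, we get
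\[
(1-q)\,\mu(x)\,E[\tau_1]\le\sum_y\mu(y)H(y,x)^2\le\mu(x)+\mu(x')+\kappa_e^2\,n^{C\eta}M_e .
\]
Since $\kappa_e^2\le C_\delta n^{\eta-1}c_e$, this shows that $E[\tau_1]=2+O(n^{-1/2})$.

The walk conditioned to hit $x$ jumps from $x'$ to $x$ with probability at least $c_e/\mu(x')\ge1/2$. Therefore
\[
E[T]\le2+\sum_{y\notin e}\mu(y)\frac{g(0,y)g(y,x)}{g(0,x)}
\le2+C_\omega n^{C\eta}\sum_{y\notin e}\mu(y)\Big(\frac{\br x}{\br y\br{y-x}}\Big)^{d-2}.
\]
The terms with $|y|\le|x|/2$ add up to at most $C_\omega\br x^2$, by the ergodic theorem. For the other terms we have $(\br x/\br y)^{d-2}\le C\br x^3\br{y-x}^{-3}$, so they add up to at most $CM_e\br x^3$. Thus $E[T]\le C_\omega n^{3/4+C\eta}$.

We have shown that $\Theta-2N$ is non-negative, with mean $O(n^{7/8})$. Since $q\asymp1/n$, it follows that $P(\Theta\ge j)=\e^{-qj/2}+O(n^{-1/16})$, uniformly in $j$. Hence
\[
v_n(x)=g(0,x)\,\frac{P(n\le\Theta<n+2k_n)}{2k_n}\sim g(0,x)\,\frac{u_e}{2n}\,\e^{-u_e/2},
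\]
which gives the claim.
\end{proof}

In particular, the edges of $\cT$ are disjoint for $n$ large. For a fixed edge, $\xi_e(n)$ decays exponentially in $n$, so we may replace $g(0,x)$ by its asymptotic form. Combining Proposition~\ref{prop:trap} with \eqref{negl}, we obtain
\begin{equation}\label{An}
\frac{2\|v_n\|^2-\mathfrak g^2\Sigma_n}{B_n}\to0\quad\text{in probability},\qquad\text{where }\ \Sigma_n:=\sum_e|e|_2^{-d/s}\xi_e .
\end{equation}
Here we also used that $\Sigma_n/B_n$ is tight, by Lemma~\ref{lem:sum}.

\subsection{Step 4: Poisson approximation and conclusion}
We first replace $\xi_e$ by a local variable. Let $\hat\kappa_e\ge\kappa_e$ be the effective conductance from $e$ to $\{y:|y-e|>n^{2\eta}\}$, and let $\hat u_e=n\hat\kappa_e/c_e$. Call $e$ \emph{marked} if $\hat u_e<1/\delta$. Set $\hat\xi_e=n^{-2}c_e\hat u_e^2\e^{-\hat u_e}$ if $e$ is marked and no other edge within distance $3n^{2\eta}$ is marked. Otherwise set $\hat\xi_e=0$. We claim that
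\begin{equation}\label{local}
\lim_{\delta\to0}\limsup_{n\to\infty}B_n^{-s}\,\E\big[|\xi_e-\hat\xi_e|^s\big]=0 .
\end{equation}
If $u_e\ge1/(2\delta)\ge2$, then $\hat\xi_e\le\xi_e$, and \eqref{Bn} applies. If $u_e<1/(2\delta)$ and $e$ is not clean, we use $\xi_e,\hat\xi_e\le c_e/n^2$ and \eqref{unclean}.

Suppose finally that $u_e<1/(2\delta)$ and that $e$ is clean. From a site $y$ at distance more than $n^{2\eta}$, the walk hits $e$ with probability at most $\kappa_e\max_{x\in e}g(y,x)\le Cn^{\eta+2\eta(2-d)}$. So $\hat\kappa_e\sim\kappa_e$ uniformly, and $e$ is marked. Any other edge $f$ within distance $3n^{2\eta}$ has an endpoint $y\notin e$, so that $c_f/\hat\kappa_f\le c_f\,g(y,y)\le n^{C\eta}$ by \eqref{clean}. Thus $f$ is not marked, and $|\xi_e-\hat\xi_e|\le o(1)\,c_e/n^2$. This proves \eqref{local}.

Fix $\lambda>0$, and let $Y_e=\lambda|e|_2^{-d/s}\hat\xi_e/B_n$. Given $\omega$, let the $\chi_e$ be independent Bernoulli variables with parameters $1-\e^{-Y_e}$. Each $\chi_e$ is independent of the family of $\chi_f$ with $|f-e|>10n^{2\eta}$. The Chen--Stein bound \cite[Thm.~1]{AGG} gives
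\begin{equation}\label{CS}
\Big|\E\big[\e^{-\sum_eY_e}\big]-\e^{-\sum_e\E[\chi_e]}\Big|
\le C\sum_{|e-f|\le10n^{2\eta}}\Big(\E[\chi_e]\,\E[\chi_f]+\E[\chi_e\chi_f]\ind_{\{e\neq f\}}\Big),
\end{equation}
because the first expectation is the probability that all the $\chi_e$ vanish.

Let $Y'_e\ge Y_e$ be defined with $n^{-2}c_e\ind_{\{e\text{ marked}\}}$ in place of $\hat\xi_e$. As in Lemma~\ref{lem:sum}, $\sum_e\E[1\wedge Y'_e]\le C_{\delta,\lambda}$. For $e\ne f$ we have
\[
\E[\chi_e\chi_f]\le\E[1\wedge Y_e']\;\P(f\text{ marked}).
\]
Indeed, the left-hand side vanishes if $|e-f|\le3n^{2\eta}$, and otherwise we use independence. By \eqref{tail} and $\E[c^{-\beta}]<\infty$, we have $\P(f\text{ marked})\le C_\delta n^{-\varepsilon_0}$ for some $\varepsilon_0>0$ that does not depend on $\eta$. So the right-hand side of \eqref{CS} is $O(n^{2d\eta-\varepsilon_0})$, which tends to $0$.

It remains to evaluate $\sum_e\E[\chi_e]=\E[\Phi(\lambda\hat\xi_e/B_n)]$, where $\Phi(y)=\sum_f(1-\exp(-y|f|_2^{-d/s}))$. We have $\Phi(y)\le Cy^s$ for all $y$. Comparison with an integral gives $\Phi(y)\sim dV_d\Gamma(1-s)y^s$ as $y\to\infty$. Since $\P(\hat\xi_e\ne0)\to0$, bounded values of $\hat\xi_e/B_n$ do not contribute, and
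\[
\sum_e\E[\chi_e]=d\,V_d\,\Gamma(1-s)\,\lambda^s\,B_n^{-s}\,\E[\hat\xi_e^s]+o(1).
\]
Letting $n\to\infty$ and then $\delta\to0$, we deduce from \eqref{local} and Lemma~\ref{lem:sum} that $\Sigma_n/B_n\Rightarrow(dV_d\Gamma(1-s))^{1/s}Z$.

By \eqref{An}, $2\|v_n\|^2/B_n$ has the limit stated in Theorem~\ref{thm:stable}. With $n'=n-2k_n$, Lemma~\ref{lem:v} gives $2\|v_n\|^2\le r_n\le2\|v_{n'}\|^2$. Since $B_{n'}\sim B_n$, the ratio $r_n/B_n$ has the same limit. \qed

\appendix

\section{Proofs of the properties of traps}\label{app}

\subsection{Islands are small: proof of Lemma~\ref{lem:isl}}
Among any $k$ sites, at least half have the same parity. So they are all bad with probability at most $(2dp_0)^{k/2}$. There are at most $C_d^k$ $*$-connected sets of size $k$ through a given site. If $x$ lies in the filling of such a set, the set is within distance $k$ of $x$. Hence, for $p_0$ small,
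\begin{equation}\label{peierls}
\P(x\text{ is in the filling of a bad component of size at least }k)\le\tfrac14\e^{-k}.
\end{equation}
In particular maximal fillings exist, and $\ell(0)$ has all moments. So does $L(0)$, since $L(0)^p\le\sum_z\ell(z)^{2p}\br z^{-p}$. The bound $L\le n^{1/8}$ follows by Borel--Cantelli.

Let $K$ be a bad component, with filling $\hat K$. A site outside $\hat K$ that is $*$-adjacent to $\hat K$ is $*$-adjacent to $K$, as one sees by following a shortest path between the two sites. Such a site is not bad. Any other bad component therefore lies inside $\hat K$, or is disjoint from it and not $*$-adjacent to it. It follows that two fillings are nested, or are disjoint and not $*$-adjacent. The set $\partial I$ is the exterior $*$-boundary of a finite $*$-connected set, and is therefore connected \cite{Ti}.

Define $\ell_n(x)\le\ell(x)$ using only the bad components of size at most $\log^2n$. By \eqref{peierls}, eventually no larger component has a filling that meets $[-3n,3n]^d$, so $\ell_n=\ell$ there. The variable $\ell_n(x)$ is at most $(\log n)^{2d}$, and depends only on the edges within distance $\log^2n+2$ of $x$. We split $Q$ into $(C\log^2n)^d$ classes of independent variables and apply Hoeffding's inequality. This gives $\sum_{x\in Q}\ell_n(x)^2\le(1+\E[\ell(0)^2])|Q|$, except with stretched exponentially small probability. The number of sites of $Q$ in islands is handled in the same way, and Borel--Cantelli concludes. \qed

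\subsection{Flattening: proof of Lemma~\ref{lem:flat}}
Let $\cE_I(f)$ be the energy of $f$ on the edges inside $I\cup\partial I$. A site belongs to at most $3^d$ such sets, so $\sum_I\cE_I(f)\le C\cE(f)$. A site $x\in I$ is joined to $\partial I$ by at most $|I|$ edges of conductance at least $b(x)$. Two sites of $\partial I$ are joined, within $\partial I$, by at most $3^d|I|$ edges of conductance at least $A^{-1}$. Since $b(x)\le A$, Cauchy--Schwarz gives \eqref{flat1}.

For $e=\{x,y\}$, let $\ell_e=\ell(x)\vee\ell(y)$. If $e$ lies inside an island, then $\nabla f_0(e)=0$. If $e$ meets no island, then $\nabla f_0(e)=\nabla f(e)$ and $c_e\ge A^{-1}$. Each of the at most $2d|I|$ edges from $I$ to $\partial I$ satisfies $(\nabla f_0(e))^2\le C|I|\cE_I(f)$. Hence
\[
\sum_e\ell_e^{-2}(\nabla f_0(e))^2\le C\cE(f).
\]
Let $\cE_Q(f)$ be the part of this sum coming from edges inside $Q$. The $\ell^1$ Poincar\'e inequality on $Q$ gives $|f_{j-1}(x)-f_j(x)|\le C2^{j(1-d)}\sum_{e\subset Q}|\nabla f_0(e)|$. By Cauchy--Schwarz, this implies \eqref{flat2}. \qed

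\subsection{Depth and number of returns: proof of Lemma~\ref{lem:depth}}
For $x\in Q\in\cQ_j$ we have $\Lambda(Q)\le2^{j(d+1)}L(x)$, and $f_j(x)\to0$ as $j\to\infty$. Summing the square roots in \eqref{flat2} gives $f_0(x)^2\le CL(x)\cE(f)$. With \eqref{flat1}, we get
\[
g(x,x)=\sup_f\frac{f(x)^2}{\cE(f)}\le\frac{CL(x)}{b(x)},
\]
which is the upper bound.

Outside the islands, the lower bound follows from $\mu(x)g(x,x)\ge1$. For $x\in I$, let $S(x)$ be the set of sites joined to $x$ by conductances strictly larger than $b(x)$. Then $S(x)\subset I$, and the edges leaving $S(x)$ have conductance at most $b(x)$. Hence $g(x,x)\ge(2d|I|b(x))^{-1}$, and $|I|\le L(x)$. \qed

\subsection{Wells and walls: proof of Lemma~\ref{lem:ww}}
Let $e=e(x)$. Clearly $\mu(x)\le2dc_e$. Also $L(x)\le L_e$, because making more sites bad only enlarges the islands. If $x$ is outside the islands, or if $S(x)=\{x\}$, then $\mu(x)/b(x)\le C$. Otherwise $e\subset S(x)$, and the barrier defined by $S(x)$ shows that $b(x)\ge w_e$. In all cases $\Delta(x)\le CD_e$.

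Now let $e$ be any edge, and replace $c_e$ by $2A$. This changes none of $\kappa_e$, $w_e$ and $L_e$. For $x\in e$ we now have $e\subset S(x)$, so $1/\kappa_e\le g(x,x)\le CL_e/w_e$. Thus $c_e/\kappa_e\le CD_e$.

Since $c_e$ is independent of $(w_e,L_e,M_e)$, the bound \eqref{ww} follows from
\begin{equation}\label{wall}
\E\big[L_e^pM_e;\ w_e<\varepsilon\big]\le C_p\,\P(m\wedge A^{-1}<\varepsilon)\qquad\text{for all }\varepsilon\in(0,\infty].
\end{equation}
It suffices to prove \eqref{wall} with $M_e$ replaced by $\phi=1$, or by $\phi=c_f+c_f^{-\beta}\ind_{\{f\notin\partial e\}}$, uniformly in $f\ne e$. Condition on the type of each edge, namely whether its conductance is below $A^{-1}$, in $[A^{-1},A]$, or above $A$. This determines $L_e$. The conductances remain independent, and $\phi$ has a bounded conditional mean. This settles the case $\varepsilon>A^{-1}$.

Let $\varepsilon\le A^{-1}$, and assume that $\P(c<A^{-1})>0$, since otherwise there is nothing to prove. If $w_e<\varepsilon$, then all conductances of some barrier $\Pi$ are below $\varepsilon$. Each axis-parallel line meeting the enclosed set contributes two edges to $\Pi$. Hence either $\Pi=\partial e$, or $|\Pi|\ge6d-4$. We can therefore select $4d-2$ edges of $\Pi$ other than $f$, except when $f\in\Pi=\partial e$, in which case $\phi\le1$ on this event. The left-hand side of \eqref{wall}, with $\phi$ in place of $M_e$, is thus at most
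\[
C\,\frac{\P(m<\varepsilon)}{\P(c<A^{-1})^{4d-2}}\sum_\Pi\E\big[L_e^p;\ \text{all conductances of $\Pi$ are below }A^{-1}\big].
\]
There are at most $C_d^k$ barriers of size $k$ around $e$, see \cite{BaB}. By Cauchy--Schwarz, the last sum is at most $\E[L_e^{2p}]^{1/2}\sum_kC_d^kp_0^{k/2}$, which is finite for $p_0$ small. \qed

\end{document}
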